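\documentclass[10pt,oneside]{amsart}

\usepackage{amssymb, amsmath, amsthm, mathrsfs}
\usepackage{geometry}
\usepackage{enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{xxthm}{Theorem}
\renewcommand{\thexxthm}{\Alph{xxthm}}
\newtheorem{xxcor}[xxthm]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\Qab}{\mathbb{Q}^{\mathrm{ab}}}
\newcommand{\mcC}{\mathcal{C}}
\newcommand{\mcH}{\mathcal{H}}
\newcommand{\mcK}{\mathcal{K}}
\newcommand{\mcP}{\mathcal{P}}
\newcommand{\mcT}{\mathcal{T}}
\newcommand{\scrK}{\mathscr{K}}
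\newcommand{\boot}{\mathfrak{B}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\KK}{\mathrm{KK}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\lra}{\longrightarrow}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Loc}{Loc}

\title{Universal coefficient theorems for actions of compact groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For an arbitrary compact Lie group $G$, we prove a universal coefficient theorem and a K\"unneth theorem in $G$-equivariant Kasparov theory. The input is the equivariant $K$-theory of finitely many subgroups. The spectral sequences stop at a page, and end in a number of columns, bounded in terms of $G$ alone. Rosenberg and Schochet treated connected groups with torsion-free fundamental group.

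After inverting the number of components, we find an invariant whose homological dimension is determined by the rank of $G$. This extends to all second countable compact groups of finite rank. For profinite groups, it classifies the rational objects of the equivariant bootstrap class by sheaves over the group.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The universal coefficient theorem of Rosenberg and Schochet \cite{RS87} reduces the calculation of Kasparov groups to $K$-theory and homological algebra. It applies to a bootstrap class of $C^*$-algebras, and it is the step that turns classification by $\KK$-theory into classification by $K$-theory. Gabe and Szab\'o \cite{GS} have classified a large class of group actions on Kirchberg algebras by equivariant $\KK$-theory, so one would like the same reduction in the presence of a compact group $G$.

This problem is much older than that application. Hodgkin \cite{Hodgkin} constructed a K\"unneth spectral sequence in equivariant $K$-theory. Rosenberg and Schochet \cite{RS86} obtained universal coefficient and K\"unneth spectral sequences for $C^*$-algebras when $G$ is a connected Lie group with torsion-free fundamental group. Two things go wrong for other groups. Firstly, $K^G_*$ does not detect equivalences, so the $K$-theory of subgroups must be included. Secondly, the resulting modules can have infinite projective dimension, so the spectral sequences have infinitely many columns and their convergence is in doubt.

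There are several results for finite groups. K\"ohler \cite{Kohler} found a short exact universal coefficient sequence for groups of prime order, see also \cite{DSS, Meyer21}. Dell'Ambrogio \cite{DA} constructed spectral sequences for all finite groups using Mackey functors, with the universal coefficient spectral sequence converging conditionally. Meyer and Nadareishvili \cite{MNad} proved a short exact sequence for all finite groups after inverting the order of the group.

In this paper we show that the second difficulty always disappears after finitely many pages. This gives universal coefficient and K\"unneth theorems for every compact Lie group, with no primes inverted. We then show that the difficulty is absent away from the primes that divide the number of components. That result has the same form for connected groups and for finite groups, and it passes to groups that are not Lie.

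\subsection{Main results}

We write $\boot^G$ for the equivariant bootstrap class of Dell'Ambrogio, Emerson and Meyer \cite{DEM}. It consists of the separable $G$-$C^*$-algebras that are $\KK^G$-equivalent to an action on a type I algebra.

For $G$ a compact Lie group and $\mcH$ a finite set of closed subgroups, put $K^{\mcH}_*(A) = \bigoplus_{H \in \mcH} K^H_*(A)$. This is a module over the $\bZ/2$-graded ring $\Lambda$ of its natural operations.

\begin{xxthm}[Theorem \ref{thm:integral}]\label{thmA}
For every compact Lie group $G$ there are a finite set $\mcH$ of closed abelian subgroups and an integer $\nu$ with the following property. For $A \in \boot^G$ and any separable $G$-$C^*$-algebra $B$, there are strongly convergent spectral sequences
\begin{align*}
\Ext^s_\Lambda \big(K^\mcH_*(A), K^\mcH_*(B)\big) &\Longrightarrow \KK^G_*(A,B), \\
\Tor_s^\Lambda \big(K^\mcH_*(A), K^\mcH_*(B)\big) &\Longrightarrow K^G_*(A \otimes B).
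\end{align*}
In both, page $\nu+1$ is the final page and it vanishes for $s \geqslant \nu$. The same holds for any larger finite set $\mcH$.
\end{xxthm}

The reading of the $\Tor$ term is made precise in Theorem \ref{thm:integral}: the $K$-groups of $B$ carry a twist by the tangent representations of the orbits $G/H$. For finite $G$ and $\mcH$ the set of all subgroups, these are the spectral sequences of \cite{DA}. As far as we know, their strong convergence is new in that case.

Now let $k$ be a subring of $\bQ$. Put $\delta = 0$ if $k = \bQ$ and $\delta=1$ otherwise. An object is \emph{$k$-local} if every integer that is invertible in $k$ acts invertibly on it. The \emph{rank} of a compact group is the supremum of the ranks of its Lie quotients.

\begin{xxthm}[Theorems \ref{thm:liedim} and \ref{thm:compactdim}, Corollary \ref{cor:localss}]\label{thmB}
Let $G$ be a second countable compact group of finite rank $r$. Assume that the order of every finite quotient of $G$ is invertible in $k$. There is an additive category $\mcP(G)$, made from Cartan subgroups, whose modules give universal coefficient and K\"unneth spectral sequences for $A \in \boot^G$ and $k$-local $B$.

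The homological dimension of the category of countable $\mcP(G)$-modules is $r+\delta$ if $G$ is a Lie group, and is at most $r+\delta+1$ in general.
\end{xxthm}

For connected groups one may take $k=\bZ$. For finite groups one obtains a short exact sequence, as in \cite{MNad}. For profinite groups and $k=\bQ$, the invariant is a \emph{cyclotomic sheaf} $\scrK_*(A)$ over the space $G$, see Definition \ref{def:sheaf}.

\begin{xxthm}[Theorem \ref{thm:profinite}]
Let $G$ be a second countable profinite group. For $A \in \boot^G$ and $\bQ$-local $B$ there is a short exact sequence
\[
0 \to \Ext^1\big(\scrK_{*+1}(A), \scrK_*(B)\big) \to \KK^G(A,B) \to \Hom\big(\scrK_*(A), \scrK_*(B)\big) \to 0.
\]
Up to isomorphism, the $\bQ$-local objects of $\boot^G$ correspond bijectively to the countable $\bZ/2$-graded cyclotomic sheaves.
\end{xxthm}

Combining this with \cite{GS} gives a classification of actions.

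\begin{xxcor}[Corollary \ref{cor:kirchberg}]
For $G$ a second countable profinite group, $\scrK_*$ classifies up to cocycle conjugacy those isometrically shift-absorbing actions on stable Kirchberg algebras that are $\bQ$-local and lie in $\boot^G$. Every countable graded cyclotomic sheaf occurs.
\end{xxcor}

\subsection{Future questions}

We do not calculate the least value of $\nu$, even for cyclic groups. Nor do we know whether finitely many further invariants can always be added so as to bound the second page, as K\"ohler did for groups of prime order. Theorem \ref{thmA} is restricted to Lie groups, and we have no integral statement for a group such as the $p$-adic integers.

When the homological dimension in Theorem \ref{thmB} exceeds one, our results calculate morphisms but do not classify objects. It is natural to ask whether the rational bootstrap class is the $2$-periodic derived category of $\mcP(G)$-modules. This would be the analogue for $C^*$-algebras of the algebraic models proposed by Greenlees \cite{Greenlees}, whose homological dimension is also governed by the rank.

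\subsection{Strategy of the proof}

Theorem \ref{thmA} follows from Theorem \ref{thm:bounded}, which says that every object of $\boot^G$ can be built from sums of orbits in a bounded number of steps. We reduce that statement along the chain
\[
\text{compact Lie} \ \rightsquigarrow \ \text{abelian} \ \rightsquigarrow \ \text{finite abelian} \ \rightsquigarrow \ \text{cyclic}.
\]
For a cyclic group, the action of a generator is a natural automorphism $\alpha$ of every object. The cone of $1-\alpha$ is restricted from the circle group. The cone of the Euler class $e$ of the reduced regular representation is built from proper subgroups. Both cones are therefore under control.

The key input is Theorem \ref{thm:nilpotence}, which states that one fixed power of $(1-\alpha)e$ vanishes on all finite objects. Taking tensor powers of an object replaces $\alpha$ by its powers, and this lets us deduce the theorem from the case of prime order.

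Section \ref{sec:dimension} proves Theorem \ref{thmB} and does not use Sections \ref{sec:central} and \ref{sec:uct}. There we show that every object is a retract of objects induced from Cartan subgroups, where the coefficient rings are regular. Section \ref{sec:profinite} treats profinite groups.

\section{Basics on equivariant Kasparov theory}

We collect the facts that we need and fix notation. All groups are compact and second countable, and all subgroups are closed. A \emph{$G$-algebra} is a separable $C^*$-algebra with a continuous action of $G$.

\subsection{The Kasparov category}

The following can be found in Kasparov \cite{Kasparov}, Meyer and Nest \cite{MN} and \cite{DEM}.

\begin{enumerate}[(K1)]
\item The category $\KK^G$ is triangulated, has countable sums and satisfies $\Sigma^2 \cong \mathrm{id}$. The minimal tensor product is an exact symmetric monoidal structure that preserves sums. The graded endomorphism ring of the unit $\bC$ is the representation ring $R(G)$, in degree zero. The functor $K^G_* = \KK^G_*(\bC,-)$ preserves sums and takes countable values. Extensions with nuclear quotient give triangles. Equivariant Morita equivalences and exterior equivalences are isomorphisms.

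\item Restriction and inflation are exact, monoidal and preserve sums. The functor $\Res^G_H$ has an exact right adjoint $\Ind_H^G$ that preserves sums. We have $\Ind_H^G \bC = C(G/H)$ and a natural isomorphism $\Ind_H^G(A) \otimes B \cong \Ind_H^G(A \otimes \Res^G_H B)$.

\item For a complex representation $V$ we have $C_0(V) \cong \bC$. If $S(\chi)$ is the unit circle of a character $\chi$, then $C(S(\chi))$ is a cone of $1-\chi \colon \bC \to \bC$, up to suspension.

\item Let $G$ be a Lie group. A compact smooth $G$-manifold $M$ is a finite $G$-CW complex, by Illman \cite{Illman}. If $M$ is closed, then $C(M)$ is dualisable, with dual $C(M)^\vee = C_0(TM)$.

\item An invariant elliptic operator on a closed $G$-manifold $M$ defines a morphism $C(M) \to \bC$. Its composite with the unit $\bC \to C(M)$ is the index of the operator in $R(G)$.
\end{enumerate}

Suppose that $G$ acts holomorphically on a complex flag variety $M$. The Dolbeault operator has index $1$, so $\bC$ is a retract of $C(M)$ by (K5). This is Atiyah's holomorphic induction \cite{Atiyah}, and we use it three times.

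\subsection{The bootstrap class}

A subcategory is \emph{localising} if it is triangulated and closed under countable sums, and hence under retracts. We write $\Loc(\mcC)$ for the localising subcategory generated by $\mcC$.

\begin{definition}
The \emph{bootstrap class} $\boot^G$ is the localising subcategory of $\KK^G$ generated by the algebras $C(G/H)$. If $G$ is a Lie group, an object is \emph{finite} if it lies in the thick subcategory that they generate.
\end{definition}

By (K4), finite objects are dualisable. They are preserved by duals and tensor products, and by restriction, inflation and induction between Lie groups.

\begin{lemma}\label{lem:typeI}
An object lies in $\boot^G$ if and only if it is $\KK^G$-equivalent to an action on a type I algebra. In particular, restriction, inflation and induction preserve bootstrap classes.
\end{lemma}
\begin{proof}
By \cite[Theorem 3.10]{DEM}, the objects equivalent to type I algebras form the localising subcategory generated by the algebras $\Ind_H^G \End(V)$, for $V$ a finite dimensional projective representation of a subgroup $H$. It suffices to show that $\End(V) \in \boot^H$.

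Let $M$ be the projective space of $V$ and let $\mathcal{L}$ be its tautological line bundle. Scalars act trivially on $\Hom(\mathcal{L},V)$, so this is an $H$-vector bundle. It gives a Morita equivalence between $C(M) \otimes \End(V)$ and $C(M)$. By holomorphic induction, $\End(V)$ is a retract of $C(M)$. The latter lies in $\boot^H$ by (K4), as $H$ acts through a Lie quotient.
\end{proof}

\subsection{Resolutions}\label{subsec:resolutions}

We use the method of projective classes, see Christensen \cite{Christensen}. Let $\mcT$ be a localising subcategory of $\KK^G$. Let $\mcC \subseteq \mcT$ be a full subcategory with countably many isomorphism classes, closed under finite sums and suspension. Assume that for each $P \in \mcC$ the functor $\KK^G(P,-)$ on $\mcT$ preserves sums and takes countable values.

A \emph{$\mcC$-module} is an additive contravariant functor from $\mcC$ to countable abelian groups. Each $A \in \mcT$ gives a module $F(A) = \KK^G(-,A)$. A morphism $f$ is a \emph{ghost} if $F(f)=0$. We call an object \emph{projective} if it is a retract of a countable sum of objects of $\mcC$. For projective $Q$, the Yoneda lemma gives
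\[
\KK^G(Q,B) \cong \Hom_\mcC(F(Q),F(B)), \qquad K^G_t(Q \otimes B) \cong F(Q) \otimes_\mcC K^G_t(- \otimes B).
\]
Every projective module has the form $F(Q)$. If $A \in \Loc(\mcC)$ and $F(A)=0$, then $A \cong 0$.

\begin{proposition}\label{prop:ss}
For $A \in \Loc(\mcC)$ and $B \in \mcT$ there are spectral sequences, with $t \in \bZ/2$,
\begin{align*}
E_2^{s,t} = \Ext^s_\mcC(F(A),F(\Sigma^t B)) &\Longrightarrow \KK^G_{s+t}(A,B), \\
E^2_{s,t} = \Tor_s^\mcC(F(A),K_t^G(- \otimes B)) &\Longrightarrow K^G_{s+t}(A \otimes B).
\end{align*}
\begin{enumerate}[(i)]
\item If every composite of $\nu$ ghosts in $\Loc(\mcC)$ is zero, then they converge strongly. Page $\nu+1$ is the final page and it vanishes for $s \geqslant \nu$.
\item If $F(A)$ has projective dimension at most $\ell$, then they converge strongly and the second page vanishes for $s > \ell$.
\item If all modules have projective dimension at most one, then the first is a short exact sequence. Moreover, $F$ induces a bijection between isomorphism classes of objects of $\Loc(\mcC)$ and of $\mcC$-modules.
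\end{enumerate}
\end{proposition}
\begin{proof}
Put $A_0=A$. Inductively choose triangles $Q_s \to A_s \to A_{s+1}$, with $Q_s$ projective and $F(Q_s) \to F(A_s)$ surjective. The maps $A_s \to A_{s+1}$ are ghosts and the modules $F(\Sigma^s Q_s)$ form a projective resolution of $F(A)$. Applying $\KK^G_*(-,B)$ or $K^G_*(- \otimes B)$ gives an exact couple with the stated second page.

In (i), all the maps $A_s \to A_{s+\nu}$ are zero. Hence the filtration of the target has length at most $\nu$, and the cycles and boundaries take their final values on page $\nu+1$.

In (ii), the module $F(A_\ell)$ is projective. We may choose $F(Q_\ell) \to F(A_\ell)$ to be an isomorphism, so that $A_{\ell+1} \cong 0$.

In (iii), there are two columns, giving the short exact sequence. An isomorphism $F(A) \cong F(B)$ therefore lifts to a morphism, whose cone is zero if $A$ and $B$ lie in $\Loc(\mcC)$. A module with resolution $0 \to F(Q') \to F(Q)$ is realised by the cone of $Q' \to Q$.
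\end{proof}

\begin{lemma}\label{lem:flat}
A countable flat module over a countable additive category has projective dimension at most one.
\end{lemma}
\begin{proof}
A module is flat exactly when its category of elements is filtered, see \cite{OR}. That category is countable, so the module is the colimit of a sequence of representable modules. The telescope of the sequence is a resolution of length one.
\end{proof}

\section{Central operations for abelian groups}\label{sec:central}

This section leads to Theorem \ref{thm:nilpotence}. We first relate an action of an abelian group to an action of a finite quotient. We then use this to transport a relation from groups of prime order to all cyclic groups.

\subsection{Passing to a quotient}

\begin{lemma}\label{lem:quotient}
Let $G$ be an abelian Lie group, let $N$ be an open subgroup and let $B \in \boot^G$ have action $\beta$. There is an object $Y$, inflated from $\boot^{G/N}$, with the following properties.
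\begin{enumerate}[(i)]
\item If $N$ is a torus of dimension $r$, then $B$ is an iterated extension of $2^r$ objects, each isomorphic to $Y$ or $\Sigma Y$.
\item If $N$ is finite, then the endomorphism $\sum_{h \in N} [\beta_h]$ of $B$ factors through $Y$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\lambda$ be the regular representation of $G$ and let $\mcK$ be the algebra of compact operators on $L^2(G)$. For an $N$-algebra $E$, define
\[
\Psi(E) = (B \otimes E \otimes \mcK)^N.
\]
The fixed points are taken for the diagonal action, and $G$ acts on the result by $\beta \otimes 1 \otimes 1$. As an $N$-representation, $L^2(G)$ is a multiple of $L^2(N)$. Hence $\Psi(E)$ is a matrix algebra over the crossed product $(B \otimes E) \rtimes N$, and descent makes $\Psi$ an exact functor $\KK^N \to \KK^G$. Put $Y = \Psi(\bC)$.

The unitaries $1 \otimes \lambda_g$ are invariant multipliers of $Y$, since $G$ is abelian. They give an exterior equivalence between $\beta \otimes 1$ and the diagonal action $\beta \otimes \mathrm{Ad}\, \lambda$, which factors through $G/N$. With the diagonal action, $B \mapsto (B \otimes \mcK)^N$ is an exact functor $\KK^G \to \KK^{G/N}$ that preserves sums. It also preserves type I algebras, as subalgebras of type I algebras are type I. By Lemma \ref{lem:typeI}, $Y$ is inflated from $\boot^{G/N}$.

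Evaluation at the identity gives $\Psi(C(N)) \cong B \otimes \mcK \cong B$. If $N$ is a torus, then $C(N)$ is a tensor product of $r$ algebras $C(S(\chi))$. Statement (i) now follows from (K3).

Let $N$ be finite. The action of $C(N)$ on $\ell^2(N)$ and the unit give morphisms $C(N) \to \bC \to C(N)$. Their composite is the bimodule $C(N \times N)$. Splitting $N \times N$ into diagonal orbits shows that this is the sum of the translations by the elements of $N$. The functor $\Psi$ sends these translations to the automorphisms $\beta_h \otimes \mathrm{Ad}\, \lambda_h$ of $B \otimes \mcK$. Since $\mathrm{Ad}\, \lambda_h$ is conjugation by an invariant unitary, these have classes $[\beta_h]$. This proves (ii).
\end{proof}

\subsection{Uniform nilpotence}

For the rest of this section $G$ is cyclic of order $m$, with generator $g$ and faithful character $\chi$. On every $G$-algebra $B$, the action of $g$ is an equivariant automorphism $\alpha_B$. These automorphisms commute with all morphisms of $\KK^G$. Indeed, a morphism is represented by a Kasparov module with invariant operator, and the action of $g$ on that module identifies the two composites. Thus the commutative ring
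\[
\Omega = \bZ[\alpha,\chi]/(\alpha^m-1, \chi^m-1)
\]
acts on the identity functor of $\KK^G$. The two generators behave differently on tensor products: we have $\alpha_{B \otimes B'} = \alpha_B \otimes \alpha_{B'}$, whereas the tensor product is bilinear over $\bZ[\chi]$.

We need K\"ohler's theorem, see \cite{Kohler}, \cite{DSS} or \cite{Meyer21}. Let $G$ have prime order and let $D$ be the cone of the unit $\bC \to C(G)$. Let $F$ be the functor $\KK^G_*(\bC \oplus C(G) \oplus D,-)$, with values in graded modules over the endomorphism ring of $\bC \oplus C(G) \oplus D$. The theorem states that for $A \in \boot^G$ there is a natural short exact sequence
\[
0 \to \Ext^1(F(\Sigma A),F(B)) \to \KK^G(A,B) \to \Hom(F(A),F(B)) \to 0.
\]
By naturality, if two composable morphisms of $\boot^G$ are both killed by $F$, then their composite is zero.

\begin{lemma}\label{lem:relation}
For each prime $p$ dividing $m$, the element
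\[
z_p(\alpha,\chi) = \big( (1-\alpha)(1-\chi^{m/p}) \big)^4 \sum_{l=0}^{m/p-1} \alpha^{pl}
\]
acts as zero on every object of $\boot^G$.
\end{lemma}
\begin{proof}
Put $w = (1-\alpha)(1-\chi^{m/p})$ and first suppose that $m=p$. We have $\alpha=1$ on $\bC$ and $\chi=1$ on $C(G)$. So $w$ vanishes on both, and $w^2$ vanishes on $D$. By naturality, $w^2$ acts as zero on $F(B)$ for every $B$. Hence $w^4=0$ on $\boot^G$.

In general, let $N$ be generated by $g^p$ and let $Y$ be as in Lemma \ref{lem:quotient}. As $\chi^{m/p}$ is a faithful character of $G/N$, the first case shows that $w^4=0$ on $Y$. The endomorphism $\sum_l \alpha^{pl}$ of $B$ factors through $Y$, so it is annihilated by $w^4$.
\end{proof}

The next argument uses the fact that a tensor nilpotent endomorphism of a dualisable object is nilpotent, a familiar device in tensor triangular geometry.

\begin{theorem}\label{thm:nilpotence}
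Put $e = \prod_{j=1}^{m-1}(1-\chi^j)$. There is an integer $n$, depending only on $m$, such that $\big((1-\alpha)e\big)^n$ acts as zero on every finite object.
\end{theorem}
\begin{proof}
Let $I \subseteq \Omega$ be the ideal of elements that act as zero on all finite objects. We must show that $(1-\alpha)e$ lies in the radical of $I$. Suppose that it does not. Then there is a homomorphism $\phi$ from $\Omega$ to a field, with $\phi(I)=0$ and $\phi((1-\alpha)e) \neq 0$. Write $a = \phi(\alpha)$ and $x=\phi(\chi)$.

Since $\phi(e) \neq 0$, the element $x$ has order exactly $m$. Hence $m$ is invertible in the field and $a=x^i$ for some $i$. Since $a \neq 1$, there is a $j \geqslant 1$ such that $a^j$ has prime order $p$. Define
\[
\pi = \sum_{l=0}^{m-1} (\alpha \chi^{-i})^l, \qquad c = z_p(\chi^{ij},\chi), \qquad f = c \pi.
\]
Then $\alpha \pi = \chi^i \pi$ and $c \in \bZ[\chi]$. Moreover,
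\[
\phi(f) = \big( (1-a^j)(1-x^{m/p}) \big)^4 \cdot \frac{m}{p} \cdot m \neq 0.
\]

Let $B$ be finite. On $B^{\otimes j}$ we have $\alpha \circ \pi_B^{\otimes j} = (\alpha \pi)_B^{\otimes j} = \chi^{ij} \pi_B^{\otimes j}$. Lemma \ref{lem:relation}, applied to $B^{\otimes j}$, therefore gives
\[
c \, \pi_B^{\otimes j} = z_p(\alpha,\chi) \circ \pi_B^{\otimes j} = 0.
\]
It follows that $f_B^{\otimes j} = c^j \pi_B^{\otimes j} = 0$.

As $B$ is dualisable, $f_B$ is adjoint to a morphism $u \colon \bC \to B^\vee \otimes B$, and $u^{\otimes j}=0$. Following $u^{\otimes j}$ by the composition map $(B^\vee \otimes B)^{\otimes j} \to B^\vee \otimes B$ gives the adjoint of $f_B^j$. Hence $f_B^j=0$. Neither $f$ nor $j$ depends on $B$, so $f^j \in I$. This contradicts $\phi(f) \neq 0$.
\end{proof}

\section{The universal coefficient theorem}\label{sec:uct}

Throughout this section $G$ is a compact Lie group. We bound the number of steps needed to build an object of $\boot^G$, and then read off the consequences for the spectral sequences.

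\subsection{Bounded generation}

We count steps as in Rouquier \cite{Rouquier}.

\begin{definition}
For an object $X$, let $\langle X \rangle_1$ be the class of retracts of countable sums of copies of $X$ and $\Sigma X$. Let $\langle X \rangle_{n+1}$ be the class of retracts of objects $B$ that lie in a triangle $B' \to B \to B''$, with $B' \in \langle X \rangle_n$ and $B'' \in \langle X \rangle_1$. A class of objects is \emph{bounded} if it is contained in $\langle X \rangle_n$ for some finite object $X$ and some $n$.
\end{definition}

By the octahedral axiom, the extensions of objects of one bounded class by objects of another form a bounded class. Boundedness is preserved by adding retracts and countable sums, and by restriction, inflation and induction. If $X \in \langle X' \rangle_a$, then $\langle X \rangle_b \subseteq \langle X' \rangle_{ab}$.

Flag varieties and Euler classes are the usual means of reducing equivariant $K$-theory to cyclic subgroups. Steps 3 and 5 below follow that pattern, compare Mathew, Naumann and Noel \cite{MNN} and Arano and Kubota \cite{AK}.

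\begin{theorem}\label{thm:bounded}
For every compact Lie group $G$, the class $\boot^G$ is bounded.
\end{theorem}
\begin{proof}
\emph{Step 1: it suffices to bound the class of finite objects.}
Take $\mcC$ in Subsection \ref{subsec:resolutions} to be the category of finite objects. For $B \in \boot^G$, the functor $F(B)$ is cohomological on the triangulated category $\mcC$, so its category of elements is filtered. By Lemma \ref{lem:flat} it has projective dimension at most one. By the proof of Proposition \ref{prop:ss}(ii), $B$ is an extension of two retracts of sums of finite objects.

\emph{Step 2: the circle group $\bT$.}
Every orbit other than a point is a circle $S(\chi)$, so $\boot^\bT = \Loc(\bC)$ by (K3). The ring $R(\bT) = \bZ[t,t^{-1}]$ has global dimension two. As in Step 1, we obtain $\boot^\bT = \langle \bC \rangle_3$.

\emph{Step 3: finite abelian groups.}
We use induction on the order of $G$. Let $B \in \boot^G$ and let $\psi$ be a non-trivial character, with kernel $H$. Up to suspension, the cone of $1-\psi$ on $B$ is $B \otimes C(S(\psi))$. The circle $S(\psi)$ has two equivariant cells, both of type $G/H$. The cone is therefore an extension of two suspensions of $\Ind_H^G \Res^G_H B$. By induction, these cones form a bounded class.

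If $G$ is not cyclic, then every element lies in the kernel of a non-trivial character. Hence $\prod_{\psi \neq 1}(1-\psi) = 0$ in $R(G)$. An object is a retract of the cone of its zero endomorphism. The cone of a composite is an iterated extension of the cones of its factors. It follows that $\boot^G$ is bounded.

If $G$ is cyclic, embed it in $\bT$. As a $G$-algebra, $\Res^\bT_G \Ind_G^\bT B$ is the mapping torus of the action of a generator, with $G$ acting pointwise. For a suitable choice of $g$, it is therefore a cone of $1-\alpha$ on $B$, up to suspension. By Step 2, these cones form a bounded class. By Theorem \ref{thm:nilpotence}, the zero endomorphism of a finite object is a composite of $nm$ maps of the forms $1-\alpha$ and $1-\psi$. Hence the finite objects form a bounded class, and Step 1 applies.

\emph{Step 4: abelian groups.}
Apply Lemma \ref{lem:quotient}(i) with $N$ the identity component. The objects $Y$ form a bounded class by Step 3.

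\emph{Step 5: the general case.}
Embed $G$ in a unitary group $U(n)$ and let $M$ be the variety of complete flags in $\bC^n$. By holomorphic induction, $B$ is a retract of $B \otimes C(M)$. The space $M$ is a finite $G$-CW complex with abelian isotropy groups. So $B \otimes C(M)$ is an iterated extension of suspensions of objects $\Ind_H^G \Res^G_H B$, one for each cell, with $H$ abelian. Step 4 completes the proof.
\end{proof}

\subsection{The spectral sequences}

For a finite set of subgroups $\mcH$, put $X_\mcH = \bigoplus_{H \in \mcH} C(G/H)^\vee$ and $\Lambda = \KK^G_*(X_\mcH,X_\mcH)$. By duality and (K2),
\[
\KK^G_*(X_\mcH,A) \cong K^\mcH_*(A), \qquad K^G_*(X_\mcH \otimes B) \cong \bigoplus_{H \in \mcH} K^H_*\big(C_0(\fg/\mathfrak{h}) \otimes B\big).
\]
The first is a right $\Lambda$-module. The second is a left $\Lambda$-module, which we denote by ${}^\tau\! K^\mcH_*(B)$. For finite groups the twist by $\fg/\mathfrak{h}$ is absent.

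\begin{theorem}\label{thm:integral}
There are a finite set $\mcH_0$ of abelian subgroups and an integer $\nu$ such that the following holds for every finite set $\mcH \supseteq \mcH_0$. For $A \in \boot^G$ and any $G$-algebra $B$ there are strongly convergent spectral sequences
\begin{align*}
\Ext^s_\Lambda \big(K^\mcH_*(A), K^\mcH_*(B)\big) &\Longrightarrow \KK^G_*(A,B), \\
\Tor_s^\Lambda \big(K^\mcH_*(A), {}^\tau\! K^\mcH_*(B)\big) &\Longrightarrow K^G_*(A \otimes B).
\end{align*}
Page $\nu+1$ is the final page and it vanishes for $s \geqslant \nu$.
\end{theorem}
\begin{proof}
By Theorem \ref{thm:bounded}, $\boot^G = \langle X \rangle_n$ for a finite object $X$. As in Step 5, the finite object $X^\vee$ is a retract of $X^\vee \otimes C(M)$. It therefore lies in the thick subcategory generated by the $C(G/H)$, for $H$ in some finite set $\mcH_0$ of abelian subgroups. Taking duals, $X$ lies in the thick subcategory generated by $X_{\mcH_0}$. Hence there is a $\nu$ with $\boot^G = \langle X_\mcH \rangle_\nu$ for all $\mcH \supseteq \mcH_0$.

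Let $\mcC$ consist of the finite sums of suspensions of $X_\mcH$, so that $\mcC$-modules are countable graded $\Lambda$-modules. A ghost out of an object of $\langle X_\mcH \rangle_1$ is zero. By induction, a composite of $\nu$ ghosts out of an object of $\langle X_\mcH \rangle_\nu$ is zero. Now apply Proposition \ref{prop:ss}(i).
\end{proof}

\begin{example}
Suppose that $A \in \boot^G$ and that an integer $q$ annihilates $K^H_*(A)$ for all $H \in \mcH_0$. Multiplication by $q$ is then a ghost. Hence $q^\nu$ annihilates $\KK^G_*(A,B)$ for every $B$.
\end{example}

\section{Homological dimension}\label{sec:dimension}

We now fix a subring $k \subseteq \bQ$ and prove Theorem \ref{thmB}. Let $\one$ be the UHF algebra of infinite type with $K_0$-group $k$, with trivial action. For $k=\bZ$ we take $\one = \bC$.

The object $A \otimes \one$ is the homotopy colimit of a sequence of integer multiples of the identity of $A$. It is $k$-local, it lies in $\Loc(A)$, and $\KK^G(A \otimes \one,B) \cong \KK^G(A,B)$ for $k$-local $B$. The $k$-local objects form a tensor triangulated category $\KK^G_k$, whose unit $\one$ has endomorphism ring $R(G) \otimes k$. We work in this category and write $\boot^G_k$ for its intersection with $\boot^G$. We continue to write $C(M)$ for $C(M) \otimes \one$.

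Until Subsection \ref{subsec:compact}, $G$ is a Lie group of rank $r$ and the order of $\pi_0 G$ is invertible in $k$.

\subsection{Cartan subgroups}

\begin{definition}[Segal \cite{Segal}]
A subgroup $S$ of $G$ is a \emph{Cartan subgroup} if it is topologically generated by one element and its Lie algebra $\fs$ equals $\fg^S$.
\end{definition}

Let $\Fl$ be the variety of Borel subalgebras of $\fg \otimes \bC$. The group $G$ acts holomorphically on $\Fl$, and the identity component $G^0$ acts transitively. Let $L$ be the stabiliser of a point. Then $T = L \cap G^0$ is a maximal torus and $L/T \cong \pi_0 G$. The following facts are classical, and we include a short proof.

\begin{lemma}\label{lem:cartan}
Every Cartan subgroup is $G^0$-conjugate to a subgroup of $L$. If $S \subseteq L$ is a Cartan subgroup with image $C$ in $\pi_0 G$, then $S^0 = (T^C)^0$ and $|\pi_0 S|$ divides $|C|^2$. Every cyclic subgroup $C$ of $\pi_0 G$ arises in this way.
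\end{lemma}
\begin{proof}
A generator of $S$ fixes a point of $\Fl$, by the holomorphic Lefschetz formula. This gives the first statement. If $S \subseteq L$, then $\fs \subseteq \ft^C \subseteq \fg^S = \fs$, so $S^0 = (T^C)^0$.

Let $s \in L$ map to a generator of $C$ and put $n=|C|$. Then $s^n \in T^C$. The norm homomorphism $T \to T^C$ has connected image, and on $T^C$ it is the $n$th power map. Hence $s^{n^2} \in (T^C)^0$, which gives the bound on $\pi_0 S$.

Conversely, given $C$ and such an $s$, the group $S = (T^C)^0 \langle s \rangle$ is closed and abelian with cyclic component group. It is therefore topologically generated by one element. The sum of the positive coroots determines a regular element of $\ft$ that is fixed by $L$, and so lies in $\fs$. Hence $\fg^S \subseteq \ft$, and $\fg^S = \ft^C = \fs$.
\end{proof}

Let $H$ be a Lie group such that $\pi_0 H$ is cyclic, of order $m$ invertible in $k$. Then $R(\pi_0 H) \otimes k = \prod_{d \mid m} k[\zeta_d]$. Let $e_H \in R(H) \otimes k$ be the inflation of the idempotent of the factor $d=m$. Its character is $1$ on the components that generate $\pi_0 H$, and $0$ elsewhere. For a homomorphism $q \colon H' \to H$, characters give the following rules.
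\begin{enumerate}[(E1)]
\item If $\pi_0 q$ is not surjective, then $q^* e_H=0$. In particular, $e_H$ annihilates every object induced from a proper open subgroup.
\item If $\pi_0 q$ is surjective and $e_{H'}$ is defined, then $(q^* e_H) e_{H'} = e_{H'}$. If in addition $|\pi_0 H|$ and $|\pi_0 H'|$ have the same prime divisors, then $q^* e_H = e_{H'}$.
\end{enumerate}

By Lemma \ref{lem:cartan}, $e_S$ is defined for every Cartan subgroup $S$. Put
\[
R_S = e_S (R(S) \otimes k), \qquad X_S = \Ind_S^G(e_S \one).
\]
The group $S$ is the product of a torus and a cyclic group, so $R_S$ is a ring of Laurent polynomials in $\dim S$ variables over a ring $k[\zeta_m]$. It is regular, of global dimension $\dim S + \delta \leqslant r+\delta$. The object $X_S$ is a retract of $C(G/S)$ and hence is dualisable. By (K2),
\[
X_S \otimes B \cong \Ind_S^G(e_S \Res^G_S B), \qquad \KK^G_*(X_S^\vee,B) \cong e_S K^S_*(B).
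\]

\subsection{Projective generators}

The first result is a form of the induction theorem of \cite{Segal}, with control of the denominators.

\begin{proposition}\label{prop:retract}
There are Cartan subgroups $S_1, \dots, S_n$ such that $\one$ is a retract of $\bigoplus_i X_{S_i}$.
\end{proposition}
\begin{proof}
By holomorphic induction, $\one$ is a retract of $C(\Fl) = \Ind_L^G \one$. Put $\Gamma = L/T$. Each element of $\Gamma$ generates exactly one cyclic subgroup, so characters give
\[
\sum_{C \text{ cyclic}} \frac{|C|}{|\Gamma|} \, \mathrm{ind}_C^\Gamma(e_C) = 1
\]
in $R(\Gamma) \otimes k$. The endomorphism $\mathrm{ind}_C^\Gamma(e_C)$ of $\one$ factors through $\Ind_C^\Gamma(e_C \one)$. Inflating to $L$, we see that $\one$ is a retract of a finite sum of objects $\Ind_H^L(e_H \one)$, where $H$ is the preimage of a cyclic group $C$.

Fix such an $H$ and a Cartan subgroup $S \subseteq H$ with image $C$. The space $H/S$ is a torus with Lie algebra $\ft/\ft^C$, on which $H$ acts by affine maps. The index of its de Rham operator is $\sum_i (-1)^i \Lambda^i (\ft/\ft^C)^*$, inflated from $C$. At every generator $c$ of $C$, this virtual character has the value $\det(1-c \mid \ft/\ft^C)$. That integer is a product of values $\Phi_d(1)$ of cyclotomic polynomials, with $d>1$ dividing $|C|$. It is thus a unit of $k$, independent of $c$.

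By (K5), $e_H \one$ is a retract of $e_H C(H/S)$. By (E2) and Lemma \ref{lem:cartan}, the latter is $\Ind_S^H(e_S \one)$. Inducing to $G$ completes the proof.
\end{proof}

\begin{proposition}\label{prop:free}
For Cartan subgroups $S$ and $S'$, the object $e_S \Res^G_S X_{S'}$ is a finite sum of copies of $e_S \one$.
\end{proposition}
\begin{proof}
Put $H = G^0 S'$. By (E2) we have $X_{S'} = \Ind_H^G(e_H C(H/S'))$. We decompose its restriction to $S$ over the $S$-orbits of the finite set $G/H$. By (E1), the orbits with more than one point contribute nothing. At a fixed point we may conjugate $S'$ so that $S \subseteq H$. By (E1) again, this point contributes nothing unless $G^0 S = H$, in which case it contributes $e_S C(H/S')$.

We may therefore assume that $G = G^0 S = G^0 S'$, and we must study $e_S C(G/S')$. Choose $L$ to contain $S$. After conjugating $S'$, we may assume that it also lies in $L$. Consider the fibre bundle $G/S' \to G/L = \Fl$.

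The group $L$ permutes the Bruhat cells of $\Fl$. Filtering by the dimension of the cells, $C(G/S')$ is an iterated extension of algebras indexed by the $S$-orbits of cells. By (E1), only the $S$-invariant cells contribute after applying $e_S$. Since $\KK^S_1(e_S \one,e_S \one) = 0$, extensions between sums of copies of $e_S \one$ split. So it suffices to treat one invariant cell.

Such a cell contains a unique $T$-fixed point $gL$, with $g \in G^0$. This point is fixed by $S$, as $S$ normalises $T$. The exponential map identifies the cell with a sum of root spaces, which is a complex representation $V$ of $S$. Parallel transport along rays, for an invariant connection, identifies the preimage of the cell with $V \times Y$, where $Y$ is the fibre over $gL$. By (K3), the cell contributes $e_S C(Y)$.

The space $Y$ is the torus $L/S'$, with $S$ acting through $g^{-1}Sg \subseteq L$. Both $g^{-1}Sg$ and $S'$ map onto $C = L/T$. By Lemma \ref{lem:cartan}, both have identity component $(T^C)^0$, which is central in $L$. Hence $S^0$ acts trivially on $Y$. A generator of $S$ acts by an affine map whose linear part, on $\ft/\ft^C$, does not have $1$ as an eigenvalue. So $Y^S$ is finite. All other points of $Y$ have proper open stabilisers. By (K4) and (E1) we obtain $e_S C(Y) \cong e_S C(Y^S)$, which has the required form.
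\end{proof}

\begin{definition}
Let $\mcP(G)$ be the full subcategory of $\KK^G_k$ whose objects are the retracts of finite sums of objects $X_S$, for $S$ a Cartan subgroup.
\end{definition}

\begin{corollary}\label{cor:generators}
The category $\mcP(G)$ has countably many isomorphism classes and is closed under duals. The groups $\KK^G_1$ between its objects vanish, and $\Loc(\mcP(G)) = \boot^G_k$.

If $q \colon G' \to G$ is a surjection of Lie groups and $|\pi_0 G'|$ is invertible in $k$, then inflation sends $\mcP(G)$ into $\mcP(G')$.
\end{corollary}
\begin{proof}
By Proposition \ref{prop:retract}, every object $B$ is naturally a retract of
\begin{equation}\label{eq:retract}
\bigoplus_{i=1}^n \Ind_{S_i}^G \big( e_{S_i} \Res^G_{S_i} B \big).
\end{equation}
With Proposition \ref{prop:free}, this gives a criterion: $B \in \mcP(G)$ if and only if, for every Cartan subgroup $S$, the object $e_S \Res^G_S B$ is a retract of a finite sum of copies of $e_S \one$.

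The criterion is preserved by duals. It is preserved by inflation, using (E2) and the fact that $q$ sends Cartan subgroups onto Cartan subgroups. By (K2) it gives $\KK^G_1(B,X_S)=0$ for $B \in \mcP(G)$. Countability holds because the finitely many objects $X_{S_i}$ suffice.

For generation, \eqref{eq:retract} reduces us to showing that $e_S C(S/H) \in \Loc(e_S \one)$ for every subgroup $H$ of $S$. If $S^0 H \neq S$, this object is zero by (E1). Otherwise $S/H$ is a torus, hence a product of circles $S(\chi)$, and (K3) applies.
\end{proof}

We apply Subsection \ref{subsec:resolutions} with $\mcT = \KK^G_k$, and with $\mcC$ the finite sums of suspensions of objects of $\mcP(G)$. A $\mcC$-module is then a $\bZ/2$-graded $\mcP(G)$-module. The invariant $F(A)$ consists of the groups $e_S K^S_*(A)$, together with the operations between them.

\subsection{The case of Lie groups}

\begin{theorem}\label{thm:liedim}
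The category of $\mcP(G)$-modules has homological dimension $r+\delta$.
\end{theorem}
\begin{proof}
Put $d = r+\delta$. Call a morphism $\partial$ \emph{split} if $\partial h \partial = \partial$ for some $h$. This property is preserved by functors, by finite sums and by retracts of morphisms. A map of projective modules is split if and only if its cokernel is projective.

Let $M$ be a module. We can write a projective resolution of $M$ as $F(Q_\bullet)$, where each $Q_j$ is a countable sum of objects of $\mcP(G)$. Let $\partial \colon Q_{d+1} \to Q_d$ be the differential. We must show that $\partial$ is split.

Let $S$ be a Cartan subgroup. By Proposition \ref{prop:free}, each $e_S \Res^G_S Q_j$ is a retract of a countable sum of copies of $e_S \one$. On such objects $K^S_0$ is a fully faithful functor to projective $R_S$-modules. Evaluating the resolution at $X_S^\vee$ therefore gives a projective resolution of the $R_S$-module $M(X_S^\vee)$. As $R_S$ has global dimension at most $d$, the morphism $e_S \Res^G_S \partial$ is split. By \eqref{eq:retract}, so is $\partial$.

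For the lower bound, note that $T$ is a Cartan subgroup with $e_T=1$. We have just seen that the projective dimension of $M$ is at least that of the $R_T$-module $M(X_T^\vee)$. If $M$ is the even part of $F(C(G))$, then $M(X_T^\vee) = K^0(G/T) \otimes k$. This is a non-zero finitely generated free $k$-module, on which the augmentation ideal of $R_T$ acts nilpotently. If $k \neq \bQ$, replace $M$ by $M/pM$ for a prime $p$ that is not invertible in $k$. In both cases $M(X_T^\vee)$ is a non-zero module of finite length, supported at a maximal ideal of height $d$ in a regular ring. Its projective dimension is $d$.
\end{proof}

\begin{example}
If $G$ is connected, the Cartan subgroups are the maximal tori and we may take $k=\bZ$. The invariant is $K^T_*(A)$ with its natural operations, and the homological dimension is $r+1$. This applies to $SO(n)$ and $PU(n)$, whatever the torsion in the fundamental group.
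\end{example}

\subsection{The case of general compact groups}\label{subsec:compact}

Now let $G$ be a compact group of finite rank $r$, whose finite quotients all have order invertible in $k$. Write $G$ as the limit of a sequence of Lie quotients $G_n = G/N_n$. Let $\mcP(G)$ be the full subcategory of $\KK^G_k$ of objects inflated from some $\mcP(G_n)$. By Corollary \ref{cor:generators} it is closed under finite sums, and its objects are dualisable.

We calculate its morphisms as a colimit over the quotients, as Barnes and Sugrue \cite{BSspectra} do for the stable orbit category of a profinite group.

\begin{lemma}\label{lem:continuity}
For $P,Q \in \mcP(G_n)$, inflation gives an isomorphism
\[
\operatorname*{colim}_{j \geqslant n} \KK^{G_j}_*(P,Q) \lra \KK^G_*(P,Q).
\]
Furthermore, $\Loc(\mcP(G)) = \boot^G_k$.
\end{lemma}
\begin{proof}
By duality, the first statement reduces to $K_0^G(E) = \operatorname{colim}_j K_0^{G_j}(E)$ for a $G_n$-algebra $E$. We may assume that $E$ is unital. Classes in $K^G_0(E)$ are represented by invariant projections in algebras $\End(V) \otimes E$, with $V$ a finite dimensional representation. Relations are given by invariant partial isometries in the same algebras. Every such $V$ factors through some $G_j$, which proves the claim.

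The algebra $C(G/H)$ is the closure of the union of the algebras $C(G/HN_n)$. Averaging over $N_n$ gives equivariant conditional expectations that converge pointwise to the identity. By \cite[Section 2.4]{MN}, such an inductive limit is a homotopy colimit. Each term is inflated from $\boot^{G_n}_k$, so Corollary \ref{cor:generators} gives the second statement.
\end{proof}

The next argument is a version of Berstein's bound for countable colimits of rings \cite{Berstein}.

\begin{theorem}\label{thm:compactdim}
The category of $\mcP(G)$-modules has homological dimension at most $r+\delta+1$.
\end{theorem}
\begin{proof}
Put $d=r+\delta$. By Lemma \ref{lem:continuity}, $\mcP(G)$ is equivalent to the colimit of the categories $\mcP(G_n)$. Let $M$ be a module and let $M'$ be a covariant additive functor on $\mcP(G)$. The canonical resolution of $M$, by free modules on underlying sets, commutes with this filtered colimit. Hence
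\[
\Tor_{d+1}^{\mcP(G)}(M,M') \cong \operatorname*{colim}_n \Tor_{d+1}^{\mcP(G_n)}(M,M') = 0,
\]
by Theorem \ref{thm:liedim}. The $d$th syzygy of $M$ is therefore flat, and Lemma \ref{lem:flat} applies.
\end{proof}

\begin{corollary}\label{cor:localss}
For $A \in \boot^G$ and $k$-local $B$, there are strongly convergent spectral sequences
\begin{align*}
\Ext^s_{\mcP(G)}\big(F(A \otimes \one),F(B)\big) &\Longrightarrow \KK^G_*(A,B), \\
\Tor_s^{\mcP(G)}\big(F(A \otimes \one),K^G_*(- \otimes B)\big) &\Longrightarrow K^G_*(A \otimes B).
\end{align*}
Their second pages vanish for $s > r+\delta+1$, and for $s > r+\delta$ if $G$ is a Lie group.
\end{corollary}
\begin{proof}
Apply Proposition \ref{prop:ss}(ii) to $A \otimes \one$.
\end{proof}

\section{The classification for profinite groups}\label{sec:profinite}

In this section $G$ is profinite and $k=\bQ$, so the homological dimension is at most one. We describe the modules as sheaves and deduce the classification results.

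\subsection{Cyclotomic sheaves}

Let $\Qab$ be the field generated by the roots of unity, with Galois group $U = \widehat{\bZ}^\times$. The group $G \times U$ acts on the space $G$ by $(h,u) \cdot g = h g^u h^{-1}$.

\begin{definition}\label{def:sheaf}
A \emph{cyclotomic sheaf} is a sheaf $E$ of $\Qab$-vector spaces over $G$, with a continuous action of $G \times U$ on its \'etale space covering the action on $G$, such that:
\begin{enumerate}
\item $G$ acts by $\Qab$-linear maps and $U$ acts by semilinear maps,
\item each $g \in G$ acts trivially on the stalk $E_g$.
\end{enumerate}
It is \emph{countable} if it has countably many global sections.
\end{definition}

The second condition is modelled on the Weyl sheaves of Barnes and Sugrue \cite{BSmackey}, where the base is the space of subgroups. Cyclotomic sheaves form an abelian category with sums, in which exactness is tested on stalks. For an open subgroup $H$, compactness shows that the sections $\Gamma(H,E)$ form a discrete $H \times U$-module.

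\begin{proposition}\label{prop:sheaves}
The category of $\mcP(G)$-modules is equivalent to the category of countable cyclotomic sheaves. The graded sheaf $\scrK_*(A)$ that corresponds to $F(A \otimes \one)$ satisfies
\[
\Gamma(H,\scrK_*(A))^{H \times U} \cong K^H_*(A) \otimes \bQ
\]
for every open subgroup $H$.
\end{proposition}
\begin{proof}
For a finite $G$-set $X$, the algebra $C(X)$ is self-dual. It lies in $\mcP(G)$, by (E1) and the criterion in the proof of Corollary \ref{cor:generators}. Every object of $\mcP(G)$ is a retract of such an algebra, so we may restrict our modules to these objects. As in \cite{DA}, we have
\[
\KK^G(C(X),C(Y)) \cong K^0_G(X \times Y) \otimes \bQ,
\]
and composition is convolution of vector bundles.

Let $E_X$ be the direct image of the constant sheaf $\Qab$ along the projection
\[
\{ (g,x) \in G \times X \mid gx=x \} \lra G.
\]
It is a countable cyclotomic sheaf, with stalks $\Qab[X^g]$. The projection is a finite local homeomorphism, so adjunction gives
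\[
\Hom(E_{G/H},E) \cong \Gamma(H,E)^{H \times U}.
\]
Taking sections over a profinite space is exact and preserves sums. The same is true of taking invariants of discrete rational modules over a profinite group. Hence the $E_X$ are small and projective.

We next show that they generate. Take $v \in E_g$ and extend it to a global section $\sigma$. By Definition \ref{def:sheaf}(2), the sections $\sigma$ and $g\sigma$ have the same germ at $g$. Choose an open normal subgroup $N$ that fixes $\sigma$ and is so small that $\sigma = g\sigma$ on $gN$. Put $H = \langle g \rangle N$. The set $gN$ is stable under conjugation by $H$. So the restriction of $\sigma$ to $gN$, extended by zero, lies in $\Gamma(H,E)^H$. By Galois descent, this space is spanned over $\Qab$ by its $U$-invariant elements. Thus $v$ lies in the image of a sum of copies of $E_{G/H}$.

Finally, $\Hom(E_X,E_Y)$ is the space of locally constant $G \times U$-equivariant functions
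\[
\{ (g,x,y) \mid gx=x, \ gy=y \} \lra \Qab,
\]
with composition given by multiplying matrices at each $g$. Send a vector bundle $V$ over $X \times Y$ to the function $\mathrm{tr}(g \mid V_{x,y})$. This takes convolution to composition. On an orbit $G/H$ of $X \times Y$, it is the character map from $R(H) \otimes \bQ$ to the $U$-equivariant locally constant class functions on $H$. That map is bijective, because the irreducible characters are $U$-equivariant and form a $\Qab$-basis of the locally constant class functions.

So the $E_X$ are small projective generators, and they span a category equivalent to that spanned by the $C(X)$. The functor $E \mapsto \Hom(E_{-},E)$ is therefore an equivalence onto the additive contravariant functors on that category. On both sides, the countable objects are the quotients of countable sums of generators. The last statement follows by evaluating at $C(G/H)$.
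\end{proof}

\begin{theorem}\label{thm:profinite}
For $A \in \boot^G$ and $\bQ$-local $B$ there is a short exact sequence
\[
0 \to \Ext^1\big(\scrK_{*+1}(A), \scrK_*(B)\big) \to \KK^G(A,B) \to \Hom\big(\scrK_*(A), \scrK_*(B)\big) \to 0.
\]
The functor $\scrK_*$ induces a bijection between the isomorphism classes of objects of $\boot^G_\bQ$ and those of countable $\bZ/2$-graded cyclotomic sheaves.
\end{theorem}
\begin{proof}
Combine Theorem \ref{thm:compactdim} for $r=\delta=0$ with Propositions \ref{prop:ss}(iii) and \ref{prop:sheaves}.
\end{proof}

\subsection{Actions on Kirchberg algebras}

We use two results of Gabe and Szab\'o \cite{GS}, to which we refer for the definition of an isometrically shift-absorbing action. For a compact group all actions are amenable, and the results read as follows. Every action on a separable nuclear $C^*$-algebra is $\KK^G$-equivalent to an isometrically shift-absorbing action on a stable Kirchberg algebra. Two actions of the latter kind are cocycle conjugate if and only if they are $\KK^G$-equivalent.

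\begin{corollary}\label{cor:kirchberg}
Consider the isometrically shift-absorbing actions of a profinite group $G$ on stable Kirchberg algebras that lie in $\boot^G_\bQ$. The functor $\scrK_*$ induces a bijection from their cocycle conjugacy classes to the isomorphism classes of countable $\bZ/2$-graded cyclotomic sheaves.
\end{corollary}
\begin{proof}
By Lemma \ref{lem:typeI}, every object of $\boot^G_\bQ$ is equivalent to an action on a nuclear algebra. The results just quoted identify the cocycle conjugacy classes in question with the isomorphism classes in $\boot^G_\bQ$. Now apply Theorem \ref{thm:profinite}.
\end{proof}

\begin{example}
By Theorem \ref{thm:liedim}, the rational homological dimension is also one for every compact Lie group of rank one, such as $O(2)$ or $SO(3)$. The same proof classifies the corresponding actions of these groups by graded $\mcP(G)$-modules.
\end{example}

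\end{document}
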